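\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bM}{\bar M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Pure multisolitons]{Pure Multisolitons for the Focusing Energy Critical Wave Equation in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct multisoliton solutions without radiation to the focusing energy critical wave equation in $\R^3$, for any number of ground states and any distinct velocities. Their scales are powers of time, and the exponents are zeros of an explicit determinant. Conversely, we show that every pure multisoliton selects such a zero, with no assumption on the rate of convergence. This decides which signs occur for almost every choice of velocities. Equal signs always occur. Two solitons of opposite signs occur if and only if their relative rapidity $\theta$ satisfies $\sinh\theta\ge e\theta$. We also prove that collisions are inelastic for two solitons, for equal signs, and for almost every choice of velocities.
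\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the focusing energy critical wave equation
\begin{equation}\label{eq:main}
\partial_{tt}u-\Delta u=u^5,\qquad x\in\R^3 .
\end{equation}
Solutions are understood to have $u[t]=(u,\partial_tu)(t)$ continuous in $\cH=\dot H^1\times L^2$, and to lie in $L^5_tL^{10}_x$ on compact time intervals. The ground state is $W(x)=(1+|x|^2/3)^{-1/2}$. For $|\ell|<1$ let $\gamma(\ell)=(1-|\ell|^2)^{-1/2}$, and let $B_\ell$ be the dilation by $\gamma(\ell)$ in the direction of $\ell$. Put
\[
W_{\lambda,z,\ell}(x)=\lambda^{-1/2}W\big(B_\ell(x-z)/\lambda\big),\qquad
\bW[\lambda,z,\ell]=(W_{\lambda,z,\ell},-\ell\cdot\nabla W_{\lambda,z,\ell}).
\]
By a soliton we mean one of the solutions $\pm W_{\lambda,z,\ell}(x-\ell t)$.

A bounded global solution is expected to split into traveling waves and a free wave. This was proved for radial data in \cite{DKM}, and along a sequence of times for general data in \cite{DJKM}. Such theorems do not say which configurations occur. The basic case of this question is the one with no free wave.

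\begin{defn}\label{def:pure}
Let $v_1,\dots,v_m$, $m\ge2$, be distinct with $|v_j|<1$, and let $\sigma_j=\pm1$. A solution of \eqref{eq:main} defined for large $t$ is a \emph{pure multisoliton} with these velocities and signs if there are $\lambda_j(t)>0$ and $z_j(t)\in\R^3$ such that, as $t\to\infty$,
\[
\Big\|u[t]-\sum_j\sigma_j\bW[\lambda_j(t),z_j(t),v_j]\Big\|_{\cH}\to0,\qquad \frac{\lambda_j(t)}{t}\to0,\qquad \frac{z_j(t)}{t}\to v_j .
\]
\end{defn}

In dimension five, Martel and Merle constructed pure multisolitons \cite{MM1,MM3}, proved inelasticity of collisions \cite{MM2}, and classified collinear multisolitons under a decay assumption \cite{MM4}. In $\R^3$ the tail $W\sim\sqrt3/|x|$ makes the interaction much stronger. Chen \cite{Ch1} overcame this tail for the defocusing equation with moving potentials. He singled out \eqref{eq:main} as an open problem, the remaining obstacle being the zero eigenfunctions and the zero resonance of the linearized operator.

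The closest result is due to Kadar \cite{K1}. He constructed multisolitons for \eqref{eq:main} whose scales converge to positive limits. They are pure for special configurations, in which the leading interaction cancels at every soliton. For general velocities they are held in place by outgoing radiation. He conjectured, in the setting of approximate solutions, that without this cancellation the scales of a pure multisoliton cannot converge. See also \cite{K2} for singularity formation in finite time, \cite{DK} for one soliton with a power law scale in the presence of radiation, and \cite{Sh} for the nonexistence of radial multi-bubbles.

To state our results, let $\gamma_j=\gamma(v_j)$ and define the relative rapidities $\theta_{jk}>0$ by $\cosh\theta_{jk}=\gamma_j\gamma_k(1-v_j\cdot v_k)$. Define the symmetric $m\times m$ matrix $\Gamma(\alpha)$ by
\begin{equation}\label{eq:Gamma}
\Gamma_{jj}(\alpha)=\alpha,\qquad \Gamma_{jk}(\alpha)=\frac{e^{\alpha\theta_{jk}}}{\sinh\theta_{jk}}\quad(j\ne k).
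\end{equation}
For real $\alpha$, the largest eigenvalue of the off-diagonal part of $\Gamma(\alpha)$ is positive and increases with $\alpha$. By the Perron--Frobenius theorem there is therefore exactly one real number $\kappa$ for which $\ker\Gamma(-\kappa)$ contains a nonzero vector $c^+$ with nonnegative entries. Moreover $\kappa>0$, all $c_j^+>0$, and $c^+$ spans this kernel.

\begin{thm}[Existence of pure multisolitons]\label{thm:ex}
Let $\alpha<\frac12$ and $c\in\R^m$ satisfy $\Gamma(\alpha)c=0$, with $c_j\ne0$ for all $j$. Then there are $T_0,\delta_0>0$, a solution $u$ of \eqref{eq:main} on $[T_0,\infty)$ and curves $z_j(t)$ such that
\[
\Big\|u[t]-\sum_j\operatorname{sgn}(c_j)\bW\big[c_j^2(t/\gamma_j)^{2\alpha},z_j(t),v_j\big]\Big\|_{\cH}+\sum_j\Big|\frac{z_j(t)}t-v_j\Big|\lesssim t^{-\delta_0}.
\]
\end{thm}

\begin{thm}[Rigidity of the scales]\label{thm:rig}
Let $u$ be any pure multisoliton. Then
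\[
\alpha:=\limsup_{t\to\infty}\frac{\log\max_j\lambda_j(t)}{2\log t}
\]
belongs to $(-\infty,\frac12]$, and there is $c\ne0$ with $\Gamma(\alpha)c=0$ and $\sigma_jc_j\ge0$ for all $j$. If all the signs are equal, then for some $A>0$ and all $j$,
\[
\lambda_j(t)=(A+o(1))\,(c_j^+)^2\,(t/\gamma_j)^{-2\kappa}.
\]
If the scales converge to positive limits $\lambda_j^\infty$, then $(\sigma_j\sqrt{\lambda_j^\infty})_j\in\ker\Gamma(0)$.
\end{thm}

The last assertion is the version of Kadar's conjecture for exact solutions. Together the two theorems give the following answer to the existence problem.

\begin{cor}\label{cor}
\textup{(i)} For any $m\ge2$ and any distinct velocities there is a pure multisoliton with equal signs. In every such solution all the solitons concentrate as $t\to\infty$.

\textup{(ii)} A pure two-soliton with opposite signs exists if and only if $\sinh\theta_{12}\ge e\,\theta_{12}$. The threshold relative speed $\tanh\theta_{12}$ is about $0.991$.

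\textup{(iii)} For almost every $(v_1,\dots,v_m)$, a pure multisoliton with signs $\sigma_j$ exists if and only if $\Gamma(\alpha)c=0$ for some $\alpha<\frac12$ and some $c$ with all $\sigma_jc_j>0$.
\end{cor}

\begin{thm}[Inelasticity]\label{thm:inel}
Assume that $m=2$, or that all the signs are equal, or that $\det\Gamma(-n)\ne0$ for $n=0,1,2,\dots$ The last condition holds for almost every choice of velocities. If a pure multisoliton $u$ extends to all $t\in\R$, then
\[
\liminf_{t\to-\infty}\int_{|x|>|t|}|\nabla_{t,x}u|^2\,dx>0 .
\]
In particular $u$ is not a pure multisoliton as $t\to-\infty$.
\end{thm}

We do not decide whether kernel vectors with vanishing entries, or the endpoint $\alpha=\frac12$, are realized. These cases concern a null set of velocities. Excited states, equal velocities and stability are not treated.

Let us explain how the strong interaction produces $\Gamma$. Put $q_j=\sigma_j\lambda_j^{1/2}$. In its rest frame, with proper time $\tau$, a soliton that emits no outgoing wave has the far field
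\[
\sqrt3\,q_j(\tau+r)/r=\sqrt3\,\big(q_j(\tau)/r+q_j'(\tau)+\dots\big).
\]
Because of the zero resonance, the linearized elliptic equation has no solution tending to a nonzero constant. So the constant term must cancel the field of the other solitons. In the original frame this reads
\begin{equation}\label{eq:law}
\dot q_j(t)+F_j(t)=0,\qquad F_j(t):=\sum_{k\ne j}\frac{q_k(r_{jk}t)}{t\sinh\theta_{jk}},\qquad r_{jk}:=\frac{\gamma_k}{\gamma_j}e^{\theta_{jk}}>1 .
\end{equation}
The functions $q_j=c_j(t/\gamma_j)^\alpha$ solve \eqref{eq:law} exactly when $\Gamma(\alpha)c=0$. This matching rule is the boundary condition of a resonant point interaction \cite{AGHH}. The entries of $\Gamma$ are Green functions of the hyperbolic space of velocities, which also plays a role in \cite{K1}.

To justify \eqref{eq:law} we write the absence of radiation as an integral equation over forward light cones. We then show that the error is bounded in $L^\infty$ by the size of the interaction. This one estimate gives both existence and rigidity, and it needs no refined approximate solution.

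Several tools come from earlier work. The estimate is proved by a blow-up argument, as in gluing methods \cite{DMW}, with a point selection as in \cite{PQS}. The Liouville theorem behind it uses a Wiener type argument in the spirit of \cite{BG}. The construction follows the backward scheme of \cite{Me,Ma}, with a topological choice of data as in \cite{CMM}. Hardy's inequality on light cones is used as in the regularity theory \cite{Gr}. Detecting inelasticity by exterior energy goes back to \cite{DKM,MM2}.

\subsection*{Notation}
We write $\la x\ra=(1+|x|^2)^{1/2}$. Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on the velocities. We use the maximum norm on $\R^m$. In the variable $s=\log t$, with $p(s)=q(e^s)$, system \eqref{eq:law} becomes $\cD p=0$, where
\[
(\cD p)_j(s)=p_j'(s)+\sum_{k\ne j}\frac{p_k(s+\log r_{jk})}{\sinh\theta_{jk}} .
\]
We measure errors in this system by $[f](s)=\sup_{0\le r\le1}|\int_s^{s+r}f|$.

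\subsection*{Organization}
Section \ref{sec:pre} sets up the modulation and the estimates on light cones. The main results are proved in Section \ref{sec:main}. The three linear lemmas used there are proved in the Appendix, independently of Section \ref{sec:main}.

\section{Preliminaries: Solitons and Light Cones}\label{sec:pre}

The advanced solution operator of the wave equation is
\[
Gf(t,x)=\int_{\R^3}\frac{f(t+|x-y|,y)}{4\pi|x-y|}\,dy .
\]
It preserves positivity and commutes with translations and Lorentz boosts. Hence $S=G(S^5)$ for every soliton $S$.

Let $V=5W^4$ and $\Lambda W=\frac12W+x\cdot\nabla W$. Then $\int W^5=4\pi\sqrt3$ and $\int V\Lambda W=-2\pi\sqrt3$. We use the following standard facts, see \cite{DM}. The kernel of $-\Delta-V$ in $\dot H^1$ is spanned by $\Lambda W$ and the $\partial_iW$. There is exactly one negative eigenvalue $-\nu^2$. It is simple, and its eigenfunction $Y$ is $O(e^{-\nu'|x|})$ for every $\nu'<\nu$. Put
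\[
\cN=\operatorname{span}\{\Lambda W,\ \partial_iW,\ t\partial_iW:\ i=1,2,3\},\qquad Y^-(t,x)=e^{-\nu t}Y(x).
\]
These functions solve $w=G(Vw)$, and $\cN$ is the tangent space at $W$ to the family of solitons.

Given parameters $(\lambda_j,z_j,\ell_j)(t)$, let $S_j^t$ be the exact soliton whose data at time $t$ are $\sigma_j\bW[\lambda_j(t),z_j(t),\ell_j(t)]$. For a function $u$ set
\begin{gather*}
W_j(t,x)=S_j^t(t,x),\quad h=u-\sum_jW_j,\quad d_j=\lambda_j(t)+|x-z_j(t)|,\quad d=\min_jd_j,\\
h_j^t(\tau,y)=(u-S_j^t)\big(t+\lambda_j(t)\tau,\ z_j(t)+\lambda_j(t)y\big),\qquad e_j(t)=\|h_j^t\|_{L^1(Q)},
\end{gather*}
where $Q=(0,1)\times\{|y|<1\}$. Boost $Y^-$ and a basis of $\cN$ to velocity $v_j$. These eight functions are analytic and linearly independent, so we can fix a dual family $Z_{j,0},\dots,Z_{j,7}\in C_c^\infty(Q)$, with $Z_{j,0}$ corresponding to $Y^-$. Put $b_j(t)=\int_Qh_j^tZ_{j,0}$.

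\begin{defn}\label{def:close}
Let $u$ be continuous on $[T,\infty)\times\R^3$, apart from a possible jump at one time. We call $u$ \emph{$\eta$-close} on $[T,\infty)$ if there are continuous parameters such that, for $t\ge T$,
\begin{gather}
\int_Qh_j^tZ_{j,i}=0\qquad(1\le i\le7),\label{eq:orth}\\
\lambda_j/t+|z_j/t-v_j|+|\ell_j-v_j|+\lambda_j^{1/2}e_j\le\eta,\label{eq:par}\\
|h|\le\eta\, d^{-1/2}.\label{eq:pw}
\end{gather}
\end{defn}

Throughout, $\eta\le\eta_0$, where $\eta_0$ is small and depends only on the velocities. By the implicit function theorem the parameters are unique and $C^1$. Write \eqref{eq:orth} as an integral in the original variables and differentiate in $t$. No derivative falls on $u$, and we get
\begin{equation}\label{eq:mod}
|\dot\lambda_j|+|\dot z_j-\ell_j|+\lambda_j|\dot\ell_j|\lesssim\lambda_j^{1/2}e_j\le\eta .
\end{equation}
In particular $|\dot q_j|\lesssim e_j$. We measure the error and the interaction by
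\[
M(t)=\|h(t)\|_{L^\infty}+\sum_je_j(t),\qquad \omega(t)=\sup_{t_1\ge t}\frac{|q(t_1)|}{t_1}.
\]
The function $M$ is locally bounded, $\omega$ is nonincreasing, and $\lambda_j^{1/2}\omega\le\eta$. We always write $L=\eta^{-1/8}$. By \eqref{eq:par} and \eqref{eq:mod},
\begin{equation}\label{eq:slow}
\omega(t_1)\le2\omega(t)\qquad\text{if }t_1\ge\max\big(T,\ t-L^2\max_j\lambda_j(t)\big).
\end{equation}

The next two lemmas use \eqref{eq:orth} only through \eqref{eq:mod}. The first does not use \eqref{eq:pw}.

\begin{lem}\label{lem:freeze}
Let $t^*\ge T$, $\lambda^*=\lambda_j(t^*)$, $z^*=z_j(t^*)$ and $D(y)=\lambda^*+|y-z^*|$. At each point $(\tilde t,y)$ with $\tilde t\ge T$ and $|\tilde t-t^*|\le|y-z^*|$,
\[
d_j\simeq D,\qquad |S_j^{t^*}|\simeq\sqrt{\lambda^*}/D,\qquad |W_j-S_j^{t^*}|\lesssim\min\big(\sup e_j,\ \eta^{1/2}D^{-1/2}\big),
\]
where the supremum is over the times between $\tilde t$ and $t^*$.
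\end{lem}

\begin{proof}
By \eqref{eq:mod}, for all $t,\tilde t,y$,
\begin{equation}\label{eq:dS}
|\partial_tS_j^t(\tilde t,y)|\lesssim\frac{e_j(t)}{\varrho}\Big(1+\frac{|\tilde t-t|}{\varrho}\Big),\quad \varrho=\lambda_j(t)+|y-z_j(t)-\ell_j(t)(\tilde t-t)|.
\end{equation}
Both $|\dot z_j|$ and $|\ell_j|$ are bounded by a constant less than $1$, and $|\dot\lambda_j|\lesssim\eta$. Hence $\varrho\simeq D$ for $t$ between $\tilde t$ and $t^*$. This gives the first two claims and, after integration, the bound by $\sup e_j$. If $\eta D\ll\lambda^*$, then $\lambda_j\simeq\lambda^*$ at these times, so $e_j\lesssim\eta/\sqrt{\lambda^*}\lesssim\eta^{1/2}D^{-1/2}$. Otherwise $\lambda_j\lesssim\eta D$ at these times, and $W_j$ and $S_j^{t^*}$ are both $O(\eta^{1/2}D^{-1/2})$.
\end{proof}

For $D(y)=\lambda+|y-z|$, $R\ge1$ and $\tau\ge0$ we have the elementary bounds
\begin{gather}
\int\frac{\lambda^2\,dy}{D^4|x-y|}\lesssim\frac{\lambda}{D(x)},\qquad \int_{D>R\lambda}\frac{\lambda^2\,dy}{D^4|x-y|}\lesssim R^{-2},\label{eq:int1}\\
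\int_{|x-y|>\tau}\frac{dy}{D^{5/2}|x-y|}\lesssim(\tau+D(x))^{-\frac12},\qquad
\int\frac{\min(A,\varepsilon D^{-1/2})^5}{|x-y|}dy\lesssim\varepsilon^4A.\label{eq:int2}
\end{gather}

Now fix a vertex $(t,x)$ and parametrize its forward light cone by $y\mapsto(t+|x-y|,y)$. The cone meets the curve $z_j$ at exactly one time $t_j^*\ge t$. Lemma \ref{lem:freeze} applies on the whole cone with $t^*=t_j^*$. We denote the corresponding objects by $\lambda_j^*,z_j^*,D_j,S_j^*$, and put $h^*=u-\sum_jS_j^*$. They depend on the vertex. With $g:=u-G(u^5)$ we have the exact formula
\begin{equation}\label{eq:rep}
h^*(t,x)=g(t,x)+G\Big(u^5-\sum_j(S_j^*)^5\Big)(t,x).
\end{equation}

\begin{lem}\label{lem:cone}
Let $u$ be $\eta$-close. Suppose that $M+\omega\lesssim\bM$ on $[t,t+\tau]$, where $\bM^{-2}\le\tau\le\infty$. On the part $|x-y|\le\tau/2$ of the cone,
\begin{equation}\label{eq:hstar}
|h^*-h|\lesssim\max_j\sup_{[t,t+\tau]}e_j+\tau^{-1/2},\qquad |h^*|\lesssim\bM .
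\end{equation}
On the whole cone,
\[
\Big|u^5-\sum_j(S_j^*)^5\Big|\lesssim1_{|x-y|\le\tau/2}\big(|h^*|+\omega(t)\big)\sum_j(S_j^*)^4+f,
\]
where $f\ge0$ and $Gf(t,x)\lesssim\eta^2\bM+\tau^{-1/2}$.
\end{lem}

\begin{proof}
If $t_j^*\le t+\tau$, use the first bound on $W_j-S_j^*$ in Lemma \ref{lem:freeze}. Otherwise $D_j\ge\tau/2$ for $|x-y|\le\tau/2$, and we use the second. This proves \eqref{eq:hstar}.

Lemma \ref{lem:freeze} at $y=z_k^*$ gives $|z_j^*-z_k^*|\gtrsim\max(t_j^*,t_k^*)$ for $j\ne k$. Also $\sqrt{\lambda_j^*}\le t_j^*\omega(t)$. So at each point of the cone all the $S_j^*$ but one are $O(\omega(t))$. Therefore
\[
\Big|u^5-\sum(S_j^*)^5\Big|\lesssim(|h^*|+\omega(t))\sum(S_j^*)^4+|h^*|^5 .
\]
For $|x-y|\le\tau/2$ take $f=|h^*|^5\lesssim\min(\bM,\eta^{1/2}d^{-1/2})^5$. Elsewhere take $f=d^{-5/2}$. Then apply \eqref{eq:int2}.
\end{proof}

\section{The Construction and Rigidity of Multisolitons}\label{sec:main}

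\subsection{A priori estimates}

We first linearize near one soliton. Fix $j$ and $t_0\ge T$, and put $\lambda_0=\lambda_j(t_0)$ and $S=S_j^{t_0}$. Let $(t',x')$ be the coordinates of the rest frame of $S$, centered at $(t_0,z_j(t_0))$ and divided by $\lambda_0$. Thus $S=\sigma_j\lambda_0^{-1/2}W(x')$. The point $(t',x')=(a,0)$ has original time $t_{(a)}=t_0+\gamma(\ell_j(t_0))\lambda_0a$. Let $V_L=1_{|x'|\le L}V$.

\begin{lem}\label{lem:local}
Let $u$ be $\eta$-close on $[T,\infty)$. Suppose that $\lambda_0^{1/2}\bM\lesssim\eta$, and that $M+\omega\lesssim\bM$ on $[t_0-L^2\lambda_0,\,t_0+2L^4\bM^{-2}]\cap[T,\infty)$. Regard $w=\sigma_j(u-S)/\bM$ as a function of $(t',x')$. The following hold in the region $t\ge T$.

\textup{(a)} If $|a|\le3L$ and $t_{(a)}\ge T$, there is $N_a\in\cN$, with $N_0=0$, such that for $|t'|,|x'|\le3L$,
\[
\sigma_j(S_j^{t_{(a)}}-S)/\bM=N_a+O(L^{-4}),\qquad |w-N_a|\lesssim\big(1+|t'-a|/\la x'\ra\big)^2 .
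\]
The part of $N_a$ that is even in $x'$ is $\mu(a)\Lambda W$, where $\mu(a)=(\lambda_0-\lambda_j(t_{(a)}))/(\lambda_0^{3/2}\bM)$. Moreover $|\mu'|\lesssim1$.

\textup{(b)} For $|t'|,|x'|\le L$,
\[
w=G(V_Lw)+\sigma_j(\phi+g)/\bM+O(L^{-2}),
\]
where $\phi(t,x)=\sum_{k\ne j}S_k^*(t,x)=O(\omega(t))$.
\end{lem}

\begin{proof}
(a) Let $\eta'=\lambda_0^{1/2}\bM\lesssim L^{-8}$. By \eqref{eq:mod}, in units of $\lambda_0$, the scales and velocities of $S_j^{t_{(a)}}$ and $S$ differ by $O(L\eta')$. Their centers at time $t_0$ differ by $O(L^2\eta')$. Let $N_a$ be the linear term in the Taylor expansion of $\sigma_j(S_j^{t_{(a)}}-S)/\bM$. The remainder is $O(L^4\eta')$. Translations and boosts give odd terms, and scaling gives $\mu(a)\Lambda W$.

In the given region $u-W_j=h+\sum_{k\ne j}W_k=O(\bM)$. Integrating \eqref{eq:dS}, in which $\varrho\simeq\lambda_0\la x'\ra$, gives $|W_j-S_j^{t_{(a)}}|\lesssim\bM(1+|t'-a|/\la x'\ra)^2$. This proves (a).

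(b) At the vertex,
\[
u-S=g+\phi+G\Big(u^5-S^5-\sum_{k\ne j}(S_k^*)^5\Big).
\]
Let $y'$ be the rest frame position on the cone. Where $|y'|\le L$ we have $|w|\lesssim L^2$ by (a), and $|S_k^*|\lesssim\bM$ for $k\ne j$. So the integrand is $5S^4(u-S)+O(\lambda_0^{-3/2}L^4\bM^2)$. The error contributes $O(L^6\eta'\bM)=O(L^{-2}\bM)$.

Where $|y'|>L$, write the integrand as $(u^5-\sum_k(S_k^*)^5)+((S_j^*)^5-S^5)$. For times between $t_0$ and $t_j^*$, the center line of the frozen soliton passes within $O(L^2\eta\lambda_0)$ of $(t_j^*,z_j^*)$. Hence $\varrho\simeq D_j\simeq\lambda_0\la y'\ra$ on the cone, and \eqref{eq:dS} gives $|S_j^*-S|\lesssim\bM$ for $|y'|>L$. Now apply Lemma \ref{lem:cone} with $\tau=L^4\bM^{-2}$, and \eqref{eq:int1}. This part of the cone contributes at most
\[
C\bM\Big(L^{-2}+\sum_{k\ne j}\lambda_k^*/D_k(x)+\eta^2\Big)\lesssim L^{-2}\bM .\qedhere
\]
\end{proof}

The following is the main estimate of the paper.

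\begin{prop}\label{prop:main}
There are $\eta_0>0$ and $C$ with the following property. Let $u$ be $\eta_0$-close on $[T,\infty)$ and let $B\ge1$. If $|g(t,x)|\le B\omega(t)$ for $t\ge T$, and $|b_j(T)|\le B\omega(T)$ for all $j$, then $M(t)\le CB\omega(t)$ for all $t\ge T$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of $\eta$-close examples with $\eta\to0$, and times $t$ with $M(t)/(B\omega(t))\to\infty$. We omit the index of the sequence.

\emph{Step 1: choice of a time.} Let
\[
J(t)=\big[t-L^2\max_j\lambda_j(t),\ t+3L^4M(t)^{-2}\big]\cap[T,\infty).
\]
If $M(t_1)>4M(t)$ for some $t_1\in J(t)$, replace $t$ by $t_1$. By \eqref{eq:slow} this increases $M/\omega$. The forward steps are summable and $M$ is locally bounded, so the process stops. With $\bM=M(t)$ we then have $M\le4\bM$ and $B\omega=o(\bM)$ on $J(t)$.

\emph{Step 2: the error is large near a soliton.} Let $\tau=L^4\bM^{-2}$. For fixed $R$, formula \eqref{eq:rep}, Lemma \ref{lem:cone} and \eqref{eq:int1} give
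\[
\bM\lesssim\max_j\sup_{[t,t+\tau]}\Big(e_j+\sup_{d_j\le R\lambda_j}|h|\Big)+(R^{-2}+o(1))\bM .
\]
Fix $R$ large. Then there are $j$ and $t_0\in[t,t+\tau]$ such that
\begin{equation}\label{eq:core}
e_j(t_0)+\sup_{d_j\le R\lambda_j}|h(t_0)|\gtrsim\bM .
\end{equation}
By \eqref{eq:par} and \eqref{eq:pw}, $\lambda_0^{1/2}\bM\lesssim\eta$. Since $t-L^2\lambda_j(t)$ is increasing, Lemma \ref{lem:local} applies at $t_0$, and $(\phi+g)/\bM=o(1)$.

\emph{Step 3: the limit.} Along a subsequence $j$ is fixed, and the regions $\{t\ge T\}$ converge to $\Omega=\{t'+v_j\cdot x'\ge a_0\}$ with $a_0\in[-\infty,0]$. By part (a) with $a=0$, the functions $w$ are uniformly bounded on the part $|y'|\le L$ of all cones whose vertex lies in a given compact set. On that set, part (b) gives
\[
w=G(\chi_\rho Vw)+O(\rho^{-2})+o(1),
\]
where $\chi_\rho$ is a smooth cutoff to $|x'|\lesssim\rho$. Insert this formula into itself, with a larger $\rho$ the second time. By the energy inequality, $G\chi_\rho V$ gains one derivative locally. So up to an arbitrarily small uniform error, $w$ is locally bounded in $L^\infty_tH^2_x\cap W^{1,\infty}_tH^1_x$. Hence a subsequence converges locally uniformly to a continuous function $w_\infty$.

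By (a) and (b), $w_\infty$ satisfies the hypotheses of Lemma \ref{lem:liou}. Thus $w_\infty=N+AY^-$ with $N\in\cN$, and $A=0$ if $a_0=-\infty$. Condition \eqref{eq:orth} at $t_0$ gives $N=0$. If $a_0$ is finite, then $T\in J(t)$, so $b_j(T)=o(\bM)$. On the other hand $\sigma_jb_j(T)/\bM\to Ae^{-\nu a_0}$ by (a), because $\cN$ is invariant under translations in $t'$. So $w_\infty=0$ in all cases, which contradicts \eqref{eq:core}.
\end{proof}

We next derive the law \eqref{eq:law} for the scales.

\begin{prop}\label{prop:law}
Let $u$ be $\eta$-close on $[T,\infty)$, with $M\le B\omega$. Suppose that $u=G(u^5)$ for $T\le t\le T'$, where $T'\le\infty$. Then for $T\le t_1\le t_2\le\min(3t_1,T')$,
\[
\Big|q_j(t_2)-q_j(t_1)+\int_{t_1}^{t_2}F_j\,dt\Big|\lesssim_B\eta^{1/8}\,t_1\,\omega(t_1).
\]
\end{prop}

\begin{proof}
Take $t_0$ with $t_0\pm L^2\lambda_0\in[T,T']$. By \eqref{eq:slow}, Lemma \ref{lem:local} applies with $\bM=\omega(t_0)$, and $g=0$ in (b).

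The forward cone from $(t_0,v_jt_0)$ meets the line $x=v_kt$ at time $r_{jk}t_0$. In the rest frame of that line, the distance from the vertex to it is $t_0\sinh\theta_{jk}/\gamma_j$. The actual vertices and curves differ from these by $O(L\eta t_0)$, and $|\dot q_k|\lesssim\bM$. Hence, for $|t'|,|x'|\le L$,
\[
\phi=\sqrt3\,\gamma_jF_j(t_0)+O(L\eta\bM).
\]

Let $\psi=V_L\Lambda W$ and $I=\int\psi=-2\pi\sqrt3+O(L^{-2})$. Multiply (b) by $\psi$ and integrate over $0\le t'\le L$. Only the even part $w^e$ of $w$ contributes. By (a) with $a=t'$ we have $w^e=\mu(t')\Lambda W+O(1)$. Since $\Lambda W=(-\Delta)^{-1}\psi+O(L^{-3})$, we obtain, with $r=|x'-y|$,
\begin{multline*}
\iint\frac{\psi(x')V_L(y)}{4\pi r}\int_0^L\big(w^e(t',y)-w^e(t'+r,y)\big)\,dt'\,dx'dy\\
=\sqrt3\,\sigma_j\gamma_jLI\,F_j(t_0)/\bM+O(1).
\end{multline*}
The inner integral equals
\[
\int_0^r\big(w^e(t',y)-w^e(L+t',y)\big)dt'=-r\mu(L)\Lambda W(y)+O\big(r+r^2/\la y\ra\big).
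\]
As $r/\la y\ra\lesssim\la x'\ra$ and $|\psi|\lesssim\la x'\ra^{-5}$, the left side is $-I^2\mu(L)/4\pi+O(1)$. Therefore $\mu(L)=2\sigma_j\gamma_jLF_j(t_0)/\bM+O(1)$. By the definition of $\mu$, this says
\[
q_j(t_{(L)})-q_j(t_0)=-(t_{(L)}-t_0)\big(F_j(t_0)+O(L^{-1}\omega(t_0))\big).
\]
On $[t_0,t_{(L)}]$ the function $F_j$ varies by $O(L\eta\,\omega(t_0))$. Consecutive intervals of this type fill $[t_1,t_2]$, apart from end pieces of length $O(L^2\eta t_1)$. On those we use $|\dot q_j|+|F_j|\lesssim\omega(t_1)$. Summing proves the claim.
\end{proof}

When the scales obey power bounds, the $L^\infty$ estimate gives decay of all the other quantities.

\begin{lem}\label{lem:rate}
Let $u$ be as in Proposition \ref{prop:law}, with $T\ge2$ and $\ell_j(t)\to v_j$. Suppose that $B^{-1}t^{-B}\le\lambda_j\le Bt^{1-4\delta}$, where $0<\delta\le\frac14$. Suppose also that $d^{1/2}|h|+|\ell_j-v_j|\le Bt^{-\delta}$ for $t>T'$. Then for $T\le t\le T'$,
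\[
\Big\|u[t]-\sum_k\sigma_k\bW[\lambda_k,z_k,\ell_k]\Big\|_{\cH}+|\ell_j-v_j|+|\dot z_j-v_j|+\sup_xd^{1/2}|h|\lesssim_{B,\delta}t^{-\delta}.
\]
\end{lem}

\begin{proof}
We have $M\lesssim\omega\lesssim t^{-1/2-2\delta}$. The difference $G(u^5)[t]-\sum\sigma_k\bW[\lambda_k,z_k,\ell_k]$ solves the free wave system with a source $(f_0,f_1)$. The source consists of $u^5-\sum W_k^5$ and of derivatives of the parameters. By \eqref{eq:pw} and \eqref{eq:mod},
\[
|\nabla f_0|+|f_1|\lesssim\omega d^{-2}.
\]
The difference is the Duhamel integral of this source from $t=+\infty$, in the sense of distributions. For $G(u^5)$ this is the definition. For the solitons it follows from Huygens' principle, since their energy near the light cone tends to zero.

Let $\varphi$ be a free wave of unit energy. Split space into the regions $d\simeq R$ with $R$ dyadic. Lemma \ref{lem:led} and conservation of energy give
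\[
\int_t^{2t}\!\!\int\frac{\omega}{d^2}|\nabla_{t,x}\varphi|\lesssim\omega(t)\sum_{R\gtrsim t^{-B}}R^{-2}(tR^3)^{\frac12}\min(R,t)^{\frac12}\lesssim t^{-2\delta}\log t .
\]
Summing over dyadic times and using duality gives the bound in $\cH$.

For $t\le T'$ the function $u$ is thus a finite energy solution of \eqref{eq:main}, bounded on compact time intervals. Let $\chi$ be a cutoff to a small ball, equal to $1$ near $0$, and put $\mathcal P_j=-\int\chi(x/t-v_j)\partial_tu\nabla u\,dx$. The local conservation of momentum gives $|\dot{\mathcal P}_j|\lesssim t^{-1-2\delta}$. Also $\mathcal P_j=E_W\gamma(\ell_j)\ell_j+O(t^{-\delta})$, where $E_W>0$ is the energy of $W$. Integrating from $T'$ bounds $\ell_j-v_j$. Then \eqref{eq:mod} bounds $\dot z_j-v_j$.

Finally let $N(t)\le\eta_0$ be the supremum of $d^{1/2}|h|$ over times $\ge t$. For $|x|\le2t$ we have $d^{1/2}|h|\lesssim t^{-2\delta}$. For $|x|\ge2t$ and $t\le T'$ we use
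\[
|h|\lesssim\sum|W_j|+\sum G|W_j|^5+G|h|^5 .
\]
On the cone $\lambda_j\lesssim(|x|+D_j)^{1-4\delta}$, and $D_j(x)\simeq|x|$. Since $|W_j|^5\lesssim\lambda_j^{1/4}D_j^{-11/4}$, we get
\begin{equation}\label{eq:tail}
|W_j|+G|W_j|^5\lesssim|x|^{-1/2-\delta}\qquad(|x|\ge2t).
\end{equation}
With \eqref{eq:int2} this gives $N(t)\le C_{B,\delta}t^{-\delta}+CN(t)^5$. The last term is absorbed since $\eta_0$ is small.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Constants may now depend on $\alpha$ and $c$. Put $\sigma_j=\operatorname{sgn}c_j$, $p_j^0(s)=c_j\gamma_j^{-\alpha}e^{\alpha s}$ and $\delta=\frac14\min(1,1-2\alpha)$. Choose $\beta\in(\alpha-\delta/16,\alpha)$ so that $\det\Gamma$ has no complex zero with real part in $[\beta,\alpha)$.

Let $E$ be the space of real solutions of $\cD p=0$ that are exponential polynomials with exponents of real part less than $\beta$. It has finite dimension, see Section \ref{sec:delay}. Give it the $L^2(0,1)$ norm, and let $\pi_E$ be the orthogonal projection onto it. We will choose $K$ large, then $T_0$ large, and then let $T'\to\infty$. Implicit constants do not depend on these three numbers.

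\emph{Step 1: data for $t\ge T'$.} Let
\[
\mathcal B=\{\xi=(\xi^1,\xi^2,\xi^3)\in\R^m\times\R^{3m}\times E:\ |\xi^1|<K,\ |\xi^2|<1,\ \|\xi^3\|<1\}.
\]
For $\xi\in\mathcal B$ and $t\ge T'$, let $\tilde W_j$ be the modulated soliton with parameters
\[
\tilde q(t)=p^0(\log t)+T'^{\beta}\xi^3(\log(t/T')),\qquad \tilde z_j=v_jt+T'^{1-\delta/2}\xi_j^2,\qquad\tilde\ell_j=v_j .
\]
Let $\tilde S_j$ be the exact soliton with these parameters at time $T'$. Let $Y_j^-$ be $Y^-$ written in the rescaled rest frame of $\tilde S_j$, centered at $(T',\tilde z_j(T'))$. Set
\[
\tilde u=u_0+\sum_jk_j,\qquad u_0=\sum_j\tilde W_j,\qquad k_j=T'^{\alpha-1}\xi_j^1Y_j^- .
\]
We claim that
\begin{equation}\label{eq:g}
|\tilde u-G(\tilde u^5)|\lesssim t^{\alpha-1}\qquad(t\ge T').
\end{equation}
For $u_0$ in place of $\tilde u$, this follows from \eqref{eq:rep} and Lemma \ref{lem:cone}, with $h=0$, $\tau=\infty$ and $e_j$ replaced by $Ct^{\alpha-1}$. Next, $k_j=G(5\tilde S_j^4k_j)$. For $t\ge T'$ we have $|Y_j^-|\lesssim e^{-2c_1\rho_j}$, where $c_1>0$ and $\rho_j=T'^{-2\alpha}(t-T'+|x-\tilde z_j(T')|)$. Since $T'^{2\alpha-1}\to0$, it follows that
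\[
\Big|\tilde u^5-u_0^5-\sum5\tilde S_j^4k_j\Big|\le o(1)\,T'^{\alpha-1}\,T'^{-4\alpha}\sum e^{-c_1\rho_j}
\]
as $T'\to\infty$. The image of the right side under $G$ is $o(t^{\alpha-1})$. This proves \eqref{eq:g}.

The implicit function theorem gives parameters satisfying \eqref{eq:orth} for $\tilde u$. For $t\ge T'$ they obey
\begin{equation}\label{eq:tilde}
\Big|\frac{q_j}{\tilde q_j}-1\Big|+\frac{|z_j-\tilde z_j|}{\lambda_j}+|\ell_j-v_j|+\lambda_j^{\frac12}e_j+d^{\frac12}|h|\lesssim Kt^{2\alpha-1}\le t^{-2\delta}.
\end{equation}
By the choice of $Z_{j,0}$ we also have
\begin{equation}\label{eq:b}
b_j(T')=T'^{\alpha-1}(\xi_j^1+O(1)).
\end{equation}

\emph{Step 2: the backward problem.} Put $u=\tilde u$ for $t>T'$, and solve $u=G(u^5)$ for $t\le T'$. This is a Volterra equation in the space $\la x\ra^{-1/2}C_0(\R^3)$. Its forcing term $G(1_{t>T'}\tilde u^5)$ is continuous in $(t,\xi)$ with values in that space, by the computation giving \eqref{eq:tail}. So the solution exists locally, depends continuously on $\xi$, and continues as long as it stays bounded.

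Let $\mathcal O$ be the set of $(T,\xi)\in[T_0,T']\times\mathcal B$ such that $u$ exists on $[T,\infty)$, is $\eta$-close there for some $\eta<\eta_0$, and satisfies $\sup_{t\ge T}|q_j(t)/p_j^0(\log t)-1|<\frac12$ for all $j$. This set is relatively open. It contains $\{T'\}\times\mathcal B$ by \eqref{eq:tail}, \eqref{eq:g} and \eqref{eq:tilde}. With $p(s)=q(e^s)$, define a continuous map on $\mathcal O$ by
\[
\Phi(T,\xi)=\Big(\big(T^{1-\alpha}b_j(T)\big)_j,\ \big(T^{\frac\delta2-1}(z_j(T)-v_jT)\big)_j,\ T^{-\beta}\pi_E\big[(p-p^0)(\log T+\cdot)\big]\Big).
\]

\emph{Step 3: the zeros of $\Phi$.} Suppose that $\Phi(T,\xi)=0$. We have $\omega\simeq t^{\alpha-1}$. Proposition \ref{prop:main} and \eqref{eq:g} give $M\lesssim t^{\alpha-1}$. By \eqref{eq:b}, $|\xi^1|\le K/2$ if $K$ is large.

Lemma \ref{lem:rate} now applies. Since $z_j(T)=v_jT$, it gives $|z_j-v_jt|\lesssim t^{1-\delta}$ on $[T,T']$. Hence $|\xi^2|\lesssim T'^{-\delta/2}$, and $u$ is $Ct^{-\delta/2}$-close on $[t,\infty)$ for every $t\ge T$.

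Use Proposition \ref{prop:law} for times before $T'$. For later times use \eqref{eq:tilde} and the fact that $\tilde q$ solves \eqref{eq:law}. We obtain
\[
[\cD p](s)\le Ce^{(\alpha-\delta/16)s}\le\varepsilon e^{\beta s}\quad(s\ge\log T),\qquad\varepsilon:=CT_0^{\alpha-\delta/16-\beta}.
\]
By Lemma \ref{lem:delay}, $p-p^0=p^1+O(\varepsilon e^{\beta s})$ for an exponential polynomial solution $p^1$. By \eqref{eq:tilde}, $p-p^0=O(e^{\beta s})$ as $s\to\infty$, so $p^1\in E$. The last component of $\Phi=0$ gives $\|p^1(\log T+\cdot)\|\lesssim\varepsilon T^\beta$. Consequently
\begin{equation}\label{eq:pp0}
|p(s)-p^0(s)|\lesssim\varepsilon e^{\beta s}\qquad(s\ge\log T).
\end{equation}
For large $T_0$ this gives $\|\xi^3\|\le\frac12$, and all the inequalities defining $\mathcal O$ hold with a fixed margin. These bounds pass to limits. So the zero set of $\Phi$ is a compact subset of $\mathcal O$.

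\emph{Step 4: conclusion.} By Step 3 and homotopy invariance, the Brouwer degree of $\Phi(T,\cdot)$ on $\{\xi:(T,\xi)\in\mathcal O\}$ does not depend on $T$. By \eqref{eq:tilde} and \eqref{eq:b}, $\Phi(T',\xi)=\xi+(O(1),o(1),o(1))$. So the degree is $1$ for large $K$, and $\Phi(T_0,\cdot)$ has a zero.

For every large $T'$ we thus have a solution of \eqref{eq:main} on $[T_0,T']$. It satisfies $|u|\lesssim d^{-1/2}$, $|z_j-v_jt|\lesssim t^{1-\delta}$, \eqref{eq:pp0} and the conclusion of Lemma \ref{lem:rate}, uniformly in $T'$. Along a sequence $T'\to\infty$, the parameters converge locally uniformly, $u[t]$ converges weakly for each $t$, and $u$ converges almost everywhere. The limit solves \eqref{eq:main} with $u^5\in L^\infty_{\rm loc}L^2_x$, so it is a solution in our sense. It obeys the same bounds. Replacing $\ell_j$ by $v_j$ and $q_j$ by $c_j(t/\gamma_j)^\alpha$ costs $O(t^{\beta-\alpha})$ in $\cH$. The theorem follows with $\delta_0=\alpha-\beta$.
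\end{proof}

\subsection{Rigidity}

Definition \ref{def:pure} only involves the energy norm. We first show that the absence of radiation gives pointwise control.

\begin{lem}\label{lem:reg}
A pure multisoliton is $\eta(T)$-close on $[T,\infty)$ for large $T$, with $\eta(T)\to0$, and it satisfies $u=G(u^5)$ there. The scales in Definitions \ref{def:pure} and \ref{def:close} have ratio tending to $1$.
\end{lem}

\begin{proof}
Center at $(t,z_j(t))$ and rescale by $\lambda_j(t)$. By finite speed of propagation and continuous dependence, $u$ converges as $t\to\infty$ to the exact soliton, in $L^\infty_tL^6_x$ on compact sets. The implicit function theorem gives continuous parameters for which \eqref{eq:orth}, \eqref{eq:par} and \eqref{eq:mod} hold with $\eta\to0$. The error in $\cH$ still tends to $0$. In particular Lemma \ref{lem:freeze} is available.

By Huygens' principle, the symplectic pairing of $u[t]$ with a free wave with $C_c^\infty$ data tends to $0$. So Duhamel's formula gives $u=\lim_{t_1\to\infty}G(1_{t<t_1}u^5)$ in distributions. It remains to prove absolute convergence, continuity and \eqref{eq:pw}.

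Fix a small absolute constant $\varepsilon$. If $c_0$ is small, $t$ is large and $\rho=c_0d(t,x)$, then the norms of $\nabla_{t,x}u(t)$ in $L^2$ and of $u(t)$ in $L^6$ on $B(x,10\rho)$ are at most $\varepsilon$. So on $\{|\tilde t-t|+|y-x|\le9\rho\}$, $u$ agrees with a global solution $U$ of size $O(\varepsilon)$ in $\cH$ and in $L^5L^{10}$. By the energy flux inequality, the restriction of $U$ to any light cone has $\dot H^1(\R^3)$ norm $O(\varepsilon)$. The inequalities of Sobolev and Hardy give, for any $x_0$,
\begin{equation}\label{eq:flux}
\int_{\rm cone}U^6\,dy\lesssim\varepsilon^6,\qquad\int_{\rm cone}\frac{U^4}{|x_0-y|}\,dy\lesssim\varepsilon^4 .
\end{equation}
Thus, on almost every cone, the mean of $|u|^5$ over a ball of radius $c_0d$ is $O_{c_0}(d^{-5/2})$. By Lemma \ref{lem:freeze} and \eqref{eq:int2}, the part $|x-y|\ge c_0d(t,x)$ of $G|u|^5(t,x)$ is $O_{c_0}(d^{-1/2})$. Hence, almost everywhere,
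\[
u=\mathcal Tu+O(d^{-1/2}),\qquad \mathcal Tf(t,x):=\int_{|x-y|\le c_0d(t,x)}\frac{(u^4f)(t+|x-y|,y)}{4\pi|x-y|}dy .
\]
By \eqref{eq:flux}, $\mathcal T$ has norm $O(\varepsilon^4)$ on $d^{-1/2}L^\infty$. Consider also the larger space normed by the supremum of the $L^5L^{10}$ norms over the boxes $[t,t+\rho]\times B(x,\rho)$. It contains $u$, and by Strichartz estimates $\mathcal T$ has norm $O(\varepsilon^4)$ on it. The Neumann series therefore gives $|u|\lesssim d^{-1/2}$.

Now rescale so that $d(t,x)=1$. For large $R$, let $\chi$ be a Lipschitz cutoff to the points within distance $R$ of $(t,x)$ at which $d\ge1/R$. On a fixed neighborhood of $(t,x)$ we have $u=G(\chi u^5)+O(R^{-1/2})$. The source $\chi u^5$ is bounded in $L^\infty_tH^1_x$, so $G(\chi u^5)$ is bounded in $C_tH^2_x$, with bounds depending on $R$. Thus $u$ is continuous, $u=G(u^5)$ everywhere, and the rescaled functions $h(t,\cdot)$ are equicontinuous near $x$. Since $\|h(t)\|_{L^6}\to0$, we get $\sup_xd^{1/2}|h|\to0$.
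\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Constants may depend on $u$. By Lemma \ref{lem:reg} and Proposition \ref{prop:main}, $M\lesssim\omega$ for large $t$. Put $p(s)=q(e^s)$ and
\[
P(s)=e^s\omega(e^s)=\sup_{s'\ge s}e^{s-s'}|p(s')|=o(e^{s/2}).
\]
By \eqref{eq:mod} and Proposition \ref{prop:law},
\begin{equation}\label{eq:ode}
|p'|\lesssim P,\qquad[\cD p]=o(P)\quad\text{as }s\to\infty .
\end{equation}
This already proves the last assertion of the theorem.

The first bound shows that $\log P$ is Lipschitz. Hence $\limsup s^{-1}\log P(s)$ is finite and at most $\frac12$. By the definition of $P$ it equals $\alpha$. Let $s_1$ attain the supremum defining $P(s)$. Then $|p(s_1)|=P(s_1)$, so $|p|\ge P(s_1)/2$ on an interval of fixed length to the right of $s_1$. Therefore
\begin{equation}\label{eq:Pint}
P(s)\lesssim\int_s^\infty e^{s-s'}|p(s')|\,ds' .
\end{equation}

For $n\ge4$ choose $s_n\ge n^2$ with $P(s_n)\ge e^{(\alpha-\frac1{2n})s_n}$. On a fixed half-line $[s_0,\infty)$ let $\varphi_n(s)=A_ne^{-\alpha s-|s-s_n|/n}$, normalized by $\int\varphi_nP=1$. Then $A_n\lesssim e^{s_n/(2n)}$, so $\varphi_n\to0$ locally uniformly. By \eqref{eq:Pint} and Fubini's theorem, $\int\varphi_n|p|\simeq1$. Each $p_j$ has the fixed sign $\sigma_j$. So along a subsequence $\int\varphi_np_j\to\gamma_j^{-\alpha}c_j$, where $c\ne0$ and $\sigma_jc_j\ge0$. Since $|\varphi_n'+\alpha\varphi_n|\le\varphi_n/n$, we also have
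\begin{equation}\label{eq:avg}
\int\varphi_n(s)p_j(s+r)\,ds\to e^{\alpha r}\gamma_j^{-\alpha}c_j,\qquad\int\varphi_np_j'\to\alpha\gamma_j^{-\alpha}c_j,
\end{equation}
locally uniformly for $r\ge-1$. Integration by parts on unit intervals and \eqref{eq:ode} give $\int\varphi_n\cD p\to0$. Hence $\Gamma(\alpha)c=0$.

Now let all the signs be $+1$. Then $\alpha=-\kappa$ by the definition of $\kappa$. We claim that $p_j\simeq P$ for every $j$. By \eqref{eq:ode} and positivity, $p_k(s-1)\ge p_k(s)-o(P(s))$. So for large $s$ the supremum defining $P(s)$ is attained in $[s,s+1]$. If the claim fails, a sequence of translates $p(s+\cdot)/P(s)$ converges to a nonzero solution $\bar p\ge0$ of $\cD\bar p=0$ with some $\bar p_j(0)=0$. Its components are nonincreasing, so $\bar p_j=0$ on $[0,\infty)$. The $j$th equation then forces all components to vanish for large $s$. Solving backwards gives $\bar p=0$, a contradiction.

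It follows that $t^{-B}\lesssim\lambda_j\lesssim1$ for some $B$. By Lemma \ref{lem:rate} with $\delta=\frac14$, $u$ is $Ct^{-1/4}$-close on $[t,\infty)$. Proposition \ref{prop:law} improves \eqref{eq:ode} to $[\cD p]\lesssim e^{-s/32}P$. By Lemma \ref{lem:delay}, $p=p^1+O(e^{\beta s})$ with $\beta<-\kappa$. Here $p^1$ is an exponential polynomial solution, and the largest real part of its exponents is $-\kappa$.

Suppose that $\det\Gamma(\zeta)=0$ and $\Re\zeta=-\kappa$. The moduli of the off-diagonal entries of $\Gamma(\zeta)$ form a matrix of spectral radius $\kappa$. So $|\zeta|\le\kappa$, that is, $\zeta=-\kappa$. A nonconstant polynomial factor at this exponent would put $\Gamma'(-\kappa)c^+$ in the range of the symmetric matrix $\Gamma(-\kappa)$. This is impossible because $c^+\cdot\Gamma'(-\kappa)c^+>0$. Hence $e^{\kappa s}p_j(s)\to\sqrt A\,\gamma_j^\kappa c_j^+$ for some $A>0$.
\end{proof}

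\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from the two theorems, with $(\alpha,c)=(-\kappa,c^+)$.

For (ii) write $\theta=\theta_{12}$. A nonzero kernel vector with $c_1\ge0\ge c_2$ must be a multiple of $(1,-1)$. It exists exactly when $\alpha e^{-\alpha\theta}=1/\sinh\theta$. The left side has maximum $1/(e\theta)$, attained at $\alpha=1/\theta$. So a real root exists if and only if $\sinh\theta\ge e\theta$. In that case $\theta>2$, and there is a root in $(0,1/\theta]\subset(0,\frac12)$.

For (iii), note that for fixed $\alpha$, $\det\Gamma(\alpha)$ is real analytic on the connected set of distinct velocities. If $\alpha<1$, it tends to $\alpha^m$ as all $\theta_{jk}\to\infty$. So $\det\Gamma(\frac12)\ne0$ almost everywhere.

It remains to show that, almost everywhere, no nonzero kernel vector with real $\alpha$ has a vanishing entry. We use induction on $m$, the case $m=1$ being clear. Fix $v_1,\dots,v_{m-1}$ with this property. Their matrix is singular for countably many real $\alpha$, each time with a one-dimensional kernel $\R c$. A kernel vector for $m$ velocities with last entry zero restricts to one of these. It also satisfies $\sum_{k<m}c_ke^{\alpha\theta_{mk}}/\sinh\theta_{mk}=0$. The left side is analytic in $v_m$ and unbounded, so it vanishes only on a null set. Fubini's theorem and symmetry in the indices finish the proof.
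\end{proof}

\subsection{Collisions}

\begin{proof}[Proof of Theorem \ref{thm:inel}]
As above, $\det\Gamma(-n)\ne0$ almost everywhere for $n\ge1$. For $n=0$ the determinant is nonzero when $m=2$ or $3$. It is therefore nonzero for distant clusters of two or three velocities, and hence almost everywhere.

Suppose that the lower limit is zero, and let $\alpha,c$ be as in the proof of Theorem \ref{thm:rig}. Let $H$ be a spherical harmonic of degree $l$. Let $\chi\in C_c^\infty(1,2)$ be orthogonal to the polynomials of degree at most $l$. Consider the free wave
\[
\psi(t,x)=\int_{S^2}\chi(t+\mathbf n\cdot x)H(\mathbf n)\,d\mathbf n .
\]
By the Funk--Hecke formula it is supported where $t+|x|$ or $t-|x|$ lies in $[1,2]$, and $|\psi|\lesssim\la x\ra^{-1}$. Let $\psi_R=\psi(\cdot/R)$. Its symplectic pairing with $u[t]$ tends to $0$ as $t\to\infty$, and along a sequence $t\to-\infty$. Hence
\begin{equation}\label{eq:pair}
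\iint u^5\psi_R\,dx\,dt=0 .
\end{equation}
We evaluate this integral as $R\to\infty$; the estimates also show that it converges absolutely. Recall that $\omega(R/4)\simeq\omega(R)$.

\emph{The region $t\le R/4$.} Here $\psi_R$ is supported in $\mathcal E=\{t\le R/4,\ t+|x|\ge R\}$. On $\mathcal E$, $u$ agrees with a global solution of size $o(1)$, and
\[
u=G(1_{\mathcal E}u^5)+G(1_{t>R/4}u^5).
\]
For a vertex in $\mathcal E$ we have $t_j^*\ge R/2$ and $|x-z_j^*|\ge t_j^*/2$. So $G|S_j^*|^5=|S_j^*|\lesssim\omega(R)$ at the vertex. On the part $t>R/4$ of the cone, $|h^*|\lesssim\min(\omega(R),d^{-1/2})$ by Lemma \ref{lem:freeze}. By \eqref{eq:int2}, the second term is $O(\omega(R))$.

The operator $f\mapsto G(1_{\mathcal E}u^4f)$ has norm $o(1)$ on $L^\infty(\mathcal E)$, by \eqref{eq:flux}, and also on $L^5L^{10}(\mathcal E)$. Thus $|u|\lesssim\omega(R)$ on $\mathcal E$. Using \eqref{eq:flux} on the cones $t+|x|\in[R,2R]$, this region contributes $o(R^2\omega(R))$.

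\emph{The region $t\ge CR$, with $C$ large.} On the support of $\psi_R$ we have $d\simeq|x|$ and $|u|\lesssim\min(\omega(R),o(1)|x|^{-1/2})$. By \eqref{eq:int2} the contribution is again $o(R^2\omega(R))$.

\emph{The remaining region.} Here $|u^5-\sum W_j^5|\lesssim\omega(R)(\sum W_j^4+o(1)d^{-2})$, which contributes $o(R^2\omega(R))$. The function $W_j^5(t,\cdot)$ has integral $4\pi\sqrt3\,q_j/\gamma_j$, and it concentrates within distance $o(R)$ of $v_jt$.

So \eqref{eq:pair} becomes
\[
\sum_j\gamma_j^{-1}\int q_j(Rt)\,\psi(t,v_jt)\,dt=o(P(\log R)).
\]
The integrals are over a compact subset of $[\frac12,\infty)$. Average in $\log R$ against $\varphi_n$ and use \eqref{eq:avg}. This gives
\[
\int r^\alpha\chi(r)\,dr\int_{S^2}H(\mathbf n)\sum_jc_j\big(\gamma_j(1+\mathbf n\cdot v_j)\big)^{-1-\alpha}d\mathbf n=0 .
\]
Each of our hypotheses implies $\alpha\ne0$. Then $r^\alpha$ is not a polynomial, and we can choose $\chi$ so that the first factor is nonzero. Since $H$ is arbitrary,
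\begin{equation}\label{eq:indep}
\sum_jc_j\big(\gamma_j(1+\mathbf n\cdot v_j)\big)^{-1-\alpha}=0\qquad\text{on }S^2 .
\end{equation}

This is impossible for equal signs. For two opposite signs $\alpha>0$. So in the remaining cases $-1-\alpha$ is not a nonnegative integer. Restrict \eqref{eq:indep} to a great circle in a plane onto which the $v_j$ have distinct projections, and continue analytically in the angle. For nonzero projections, the functions $1+\mathbf n\cdot v_j$ have simple complex zeros, and these differ for different $j$. At such a zero exactly one term is singular unless $c_j=0$. At most one projection vanishes, so $c=0$, a contradiction.
\end{proof}

\section{Appendix: Linear Theory}

\subsection{A Liouville theorem}

\begin{lem}\label{lem:liou}
Let $|v|<1$, $a_0\in[-\infty,\infty)$ and $\Omega=\{t+v\cdot x\ge a_0\}$. Let $w$ be continuous on $\Omega$, with $w=G(Vw)$. Suppose that for every real $a\ge a_0$ there is $N_a\in\cN$ such that
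\[
|w-N_a|\le C\big(1+|t-a|/\la x\ra\big)^2\quad\text{on }\Omega,
\]
with $C$ independent of $a$. Then $w\in\cN\oplus\R Y^-$. If $a_0=-\infty$, then $w\in\cN$.
\end{lem}

\begin{proof}
Put $G_nf(x)=\frac1{4\pi}\int|x-y|^{n-1}V(y)f(y)\,dy$. Then $G_1\Lambda W$ is a nonzero constant and $G_1\partial_iW=0$. Since $V\partial_iW=\partial_i(W^5)$,
\[
\Pi_i:=G_2\partial_iW=\frac1{4\pi}\int\frac{x_i-y_i}{|x-y|}W^5(y)\,dy .
\]
This function is bounded and odd, and $\operatorname{div}\Pi=2W$. Hence
\begin{equation}\label{eq:nondeg}
\int V\Lambda W\ne0,\qquad\int\Pi_i\,V\partial_lW=-\frac23\delta_{il}\int W^6 .
\end{equation}

\emph{Step 1: the resolvent.} For $\Re\zeta\ge0$ let $\cK(\zeta)$ be the operator on $L^2$ with the symmetric kernel
\[
V^{1/2}(x)\frac{e^{-\zeta|x-y|}}{4\pi|x-y|}V^{1/2}(y).
\]
Since $V\lesssim\la x\ra^{-4}$, it is uniformly $C^{1,1/4}$ in $\zeta$ in the Hilbert--Schmidt norm. For $\Re\zeta>0$,
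\[
(1-\cK(\zeta))^{-1}=1+V^{1/2}(-\Delta-V+\zeta^2)^{-1}V^{1/2},
\]
whose only singularity is a simple pole at $\nu$. By the Agmon--Kato theory for short range potentials \cite{Ag}, $1-\cK(\zeta)$ is invertible for imaginary $\zeta\ne0$, and $\|\cK(\zeta)\|\to0$ as $|\zeta|\to\infty$.

We claim that $\|(1-\cK(\zeta))^{-1}\|\lesssim|\zeta|^{-2}$ near $0$. Otherwise there are $\zeta_n\to0$ and unit vectors $f_n$ with $(1-\cK(\zeta_n))f_n=o(|\zeta_n|^2)$. By compactness a subsequence converges to $V^{1/2}(A\Lambda W+b\cdot\nabla W)\ne0$. Dominated convergence, after an integration by parts in the second case, gives in $L^2$
\begin{align*}
(1-\cK(\zeta))V^{1/2}\Lambda W&=\zeta\,V^{1/2}G_1\Lambda W+o(|\zeta|),\\
(1-\cK(\zeta))V^{1/2}\partial_iW&=-\tfrac12\zeta^2\,V^{1/2}\Pi_i+o(|\zeta|^2).
\end{align*}
Pair these with $f_n$ and use the symmetry of the kernel. By \eqref{eq:nondeg} we get $A=0$ and $b=0$, a contradiction.

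\emph{Step 2: bounded solutions.} Let $\tilde w$ be a bounded solution of $\tilde w=G(V\tilde w)$ on $\Omega$. We show that $\partial_t^8(\partial_t+\nu)\tilde w=0$.

Let $\varphi$ be a test function in the interior of $\Omega$, and put $F=\partial_t^8(\partial_t-\nu)\varphi$. Let $\psi$ solve $(\partial_{tt}-\Delta-V)\psi=F$ and vanish for very negative $t$. Then $\rho=V\psi+F$ is supported in $\Omega$ and grows at most exponentially. Also $F=\rho-VG^*\rho$, where the adjoint $G^*$ is the retarded solution operator. For large $\Re\zeta$, the Laplace transform in time of $V^{-1/2}\rho$ is
\[
\zeta^8(\zeta-\nu)(1-\cK(\zeta))^{-1}V^{-1/2}\hat\varphi(\zeta).
\]
By Step 1 this is holomorphic for $\Re\zeta>0$, continuous up to the imaginary axis, and rapidly decreasing in vertical strips. On the axis it is $C^{1,1/4}$, with rapidly decreasing local norms. Indeed, on $|\zeta|\simeq r\ll1$ the $C^{1,1/4}$ norm of the inverse is $O(r^{-6})$.

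Move the inversion contour to the axis. We get $\|V^{-1/2}\rho(t)\|_{L^2}\lesssim\la t\ra^{-5/4}$, and so $\rho\in L^1(\R^{1+3})$. Since $GV$ is bounded, Fubini's theorem gives
\[
\iint\tilde wF=\iint\big(\tilde w-G(V\tilde w)\big)\rho=0 .
\]

\emph{Step 3: classification.} Let $\Delta_rw=w(\cdot+r,\cdot)-w$ for $r>0$. Elements of $\cN$ are affine in $t$. Taking $a=\max(t,a_0)$ in the hypothesis shows that $\Delta_r^2w$ is bounded on $\Omega$. Apply Step 2, divide by $r^2$ and let $r\to0$. We obtain $\partial_t^{10}(\partial_t+\nu)w=0$. By the growth bound,
\[
w=w_0(x)+tw_1(x)+t^2w_2(x)+e^{-\nu t}w_-(x).
\]

The last term is a constant multiple of $\Delta_1^3w$, so it is itself a bounded solution on $\Omega$. If $a_0=-\infty$, it vanishes. Otherwise $(-\Delta-V+\nu^2)w_-=0$ and $|w_-|\lesssim e^{\nu|v||x|}$. Fix $\nu'\in(\nu|v|,\nu)$. Outside a large ball, compare $\pm w_-$ with the supersolutions $Ce^{-\nu'|x|}+\varepsilon e^{\nu'|x|}$ and let $\varepsilon\to0$. This shows that $w_-\in L^2$, so $w_-\in\R Y$.

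The growth bound at times $t\simeq\la x\ra$ gives $|w_n|\lesssim\la x\ra^{-n}$. Comparing powers of $t$ in the equation, we find
\[
w_2=G_0w_2,\qquad w_1=G_0w_1+2G_1w_2,\qquad w_0=G_0w_0+G_1w_1+G_2w_2 .
\]
The first equation and the decay give $w_2=b\cdot\nabla W$. The second then gives $w_1=A\Lambda W+b'\cdot\nabla W$. Pair the third with $V\Lambda W$ and with $V\partial_lW$. By \eqref{eq:nondeg}, $A=0$ and $b=0$. Finally $w_0=G_0w_0$, so $w_0+tw_1\in\cN$.
\end{proof}

\subsection{The system for the scales}\label{sec:delay}

We have $\cD(e^{\zeta s}c)=e^{\zeta s}\tilde\Gamma(\zeta)c$, where $\tilde\Gamma_{jk}(\zeta)=\gamma_j^{-\zeta}\Gamma_{jk}(\zeta)\gamma_k^\zeta$. In every left half-plane $\tilde\Gamma(\zeta)=\zeta\,\mathrm{Id}+O(1)$. So $\det\Gamma$ has finitely many zeros there, and the exponential polynomial solutions with exponents in that half-plane form a space of finite dimension.

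\begin{lem}\label{lem:delay}
Suppose that $\det\Gamma\ne0$ on the line $\Re\zeta=\beta$. Let $p\in C^1([s_0,\infty);\R^m)$ grow at most exponentially, with $[\cD p](s)\le\varepsilon e^{\beta s}$. Then there is an exponential polynomial $p^1$ with $\cD p^1=0$ and $|p-p^1|\le C_\beta\,\varepsilon e^{\beta s}$ on $[s_0,\infty)$.
\end{lem}

\begin{proof}
Let $f=\cD p$ and $p^2(s)=-\int_0^1\int_s^{s+r}f(s')\,ds'dr$. Then $(p^2)'=f-\int_s^{s+1}f$. So both $p^2$ and $F=\cD(p-p^2)$ are $O(\varepsilon e^{\beta s})$ pointwise. The restriction of $\tilde\Gamma^{-1}$ to $\Re\zeta=\beta$ lies in $H^1(\R)$, so it is the Fourier transform of some $k\in L^1$. The function $p^3=(e^{\beta s}k)*(1_{s\ge s_0}F)$ is $O(\varepsilon e^{\beta s})$, and $\cD p^3=F$ for $s>s_0$.

Thus $p^1=p-p^2-p^3$ solves $\cD p^1=0$ and grows at most exponentially. Translate so that $s_0=0$. The Laplace transform $\hat p^1$ tends to $0$ at infinity in some right half-plane. By the equation, $\tilde\Gamma\hat p^1$ is an entire function determined by $p^1$ on a bounded interval, and it is bounded in every left half-plane. So $\hat p^1$ is meromorphic, has finitely many poles, and vanishes at infinity. It is therefore rational, and $p^1$ is an exponential polynomial.
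\end{proof}

\subsection{Local energy decay along a curve}

Estimates of the following type appear in \cite{Ch2}. We include a short proof.

\begin{lem}\label{lem:led}
Let $|\dot z|\le\bar v<1$ on $[t_1,\infty)$. For every free wave $\varphi$ and every $R>0$,
\[
\int_{t_1}^\infty\int_{|x-z(t)|\le R}|\nabla_{t,x}\varphi|^2\,dx\,dt\lesssim_{\bar v}R\,\|\varphi[t_1]\|_{\cH}^2 .
\]
\end{lem}

\begin{proof}
Take $t_1=0$. Each component of $\nabla_{t,x}\varphi$ is a sum of first derivatives of free waves with data $(0,f)$, where $f$ is a component of $\nabla_{t,x}\varphi(0)$. So we may assume that $\varphi[0]=(0,f)$. By Huygens' principle, the part of the tube with $nR\le t\le(n+1)R$ only sees $f$ on the shell
\[
A_n=\big\{y:\ \big||y-z(nR)|-nR\big|\le3R\big\}.
\]
By conservation of energy this part contributes at most $R\|f\|^2_{L^2(A_n)}$. The function $t-|y-z(t)|$ increases at rate at least $1-\bar v$, so the shells have bounded overlap. Summing over $n$ proves the lemma.
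\end{proof}

\end{document}
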